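\documentclass[12pt,centertags,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[a4paper,width=16.5cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathscr F}
\newcommand{\Cc}{\mathscr C}
\newcommand{\Bc}{\mathscr B}
\newcommand{\Dc}{\mathscr D}
\newcommand{\oP}{\mathcal P}
\newcommand{\oR}{\mathcal R}
\newcommand{\oN}{\mathcal N}
\newcommand{\En}{\mathcal E}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\dbar}{\overline\partial}
\newcommand{\ddb}{i\partial\overline\partial}
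\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title[Foliations: spectral gap and unique ergodicity]{Holomorphic foliations on K\"ahler surfaces: spectral gap and unique ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a holomorphic foliation on a compact K\"ahler surface with no directed positive closed current has a unique harmonic current of mass one. The singularities are arbitrary. This removes the hyperbolicity assumption from the theorems of Forn\ae ss--Sibony and Dinh--Nguy\^en--Sibony. In the same generality, the Brownian motion along the leaves is exponentially mixing. For non-degenerate singularities, it equidistributes exponentially fast, uniformly in the starting point. We adapt a method of Dinh--Kaufmann--Wu for random matrices with few moments: the leafwise heat operators decrease the Dirichlet energy of the ambient surface and have a spectral gap on its Sobolev space $W^{1,2}$.
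\end{abstract}

\maketitle

\noindent\textbf{Keywords:} holomorphic foliation, harmonic current, unique ergodicity, spectral gap, exponential mixing.

\medskip

\noindent\textbf{Mathematics Subject Classification 2020:} \texttt{37F75, 32U40, 37A25, 58J65}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The leaves of a holomorphic foliation are rarely closed, and one tries to describe them statistically. Transverse invariant measures, which Sullivan \cite{Sul} interpreted as closed currents, usually do not exist. Garnett \cite{Gar} replaced them by harmonic measures, which are stationary for the Brownian motion along the leaves. Berndtsson--Sibony \cite{BS} constructed the corresponding currents in the presence of singularities. The resulting theory is surveyed in \cite{Ngu}.

The setting of this work is the following. Let $(X,\omega)$ be a compact connected K\"ahler surface. A \textit{holomorphic foliation} $\F$ is given, on an open cover of $X$, by holomorphic $1$-forms $\alpha_j$ with isolated zeros which agree on overlaps up to non-vanishing holomorphic factors. Their zeros form the finite \textit{singular set} $E$. The leaves are the integral curves of $\ker\alpha_j$ in $X^*:=X\setminus E$. Near a singular point, $\F$ is generated by a holomorphic vector field with an isolated zero. The singularity is \textit{non-degenerate} if the linear part of this field is invertible, and \textit{hyperbolic} if moreover the ratio of its eigenvalues is not real.

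A positive $(1,1)$-current $T$ is \textit{directed} if $T\wedge\alpha_j=0$ for all $j$. Its \textit{mass} is $\int T\wedge\omega$. A \textit{harmonic current} is a directed positive current on $X$ such that $\partial\dbar T=0$. Harmonic currents of mass one always exist \cite{BS}. By analogy with groups of M\"obius maps, we call $\F$ \textit{non-elementary} if it has no non-zero directed positive closed current. This is the case for a generic foliation of any degree $d\ge2$ on $\P^2$, see \cite{Bru,DNS22}.

The unique ergodicity problem asks whether a non-elementary foliation has only one harmonic current of mass one. If so, all its leaves have the same asymptotic distribution. Compact minimal sets without singularities were treated by Forn\ae ss--Sibony \cite{FS05} and Deroin--Kleptsyn \cite{DK}. When all the singularities are hyperbolic, the problem was solved by Forn\ae ss--Sibony \cite{FS10} on $\P^2$ and by Dinh--Nguy\^en--Sibony \cite{DNS22} on every compact K\"ahler surface. See also \cite{DS18} for foliations with an invariant curve.

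The proofs in \cite{FS10,DNS22} show that a self-intersection of $T$ vanishes, through explicit estimates in the linear model of a hyperbolic singularity. Other singularities need not be linearizable. Even linear ones can behave differently: Chen \cite{Chen} showed that harmonic currents may then have a positive Lelong number. To our knowledge, the problem has remained open beyond the hyperbolic case.

From a probabilistic point of view, a singularity is a source of heavy tails, because the holonomy along a path passing close to it may have a huge distortion. Dinh, Kaufmann and Wu \cite{DKW21,DKW23} met a similar difficulty for random walks on ${\rm SL}_2(\C)$. Their idea is to let the Markov operator act on the Sobolev space $W^{1,2}$. It does not increase the Dirichlet energy, however large the matrices are. If its iterates did not contract this energy strictly, the energy densities of almost extremal functions would converge to an invariant measure. They then pass to uniform estimates by combining the Moser--Trudinger inequality with a logarithmic modulus of continuity. We carry this scheme over to foliations, and obtain first a complete answer to the above problem.

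\begin{mainthm}[Unique ergodicity]\label{thm:A}
Let $\F$ be a holomorphic foliation, with arbitrary singularities, on a compact K\"ahler surface. If $\F$ is non-elementary, then it has a unique harmonic current $T$ of mass one.

More generally, without any assumption on $\F$, either all the harmonic currents are closed, or there is a harmonic current $T$ such that every harmonic current has the form $aT+S$, with $a\ge0$ and $S$ directed, positive and closed.
\end{mainthm}

In the non-elementary case, the Nevanlinna averages of every leaf therefore converge to $T$, see Corollary \ref{cor:leaves}. Examples with non-hyperbolic singularities are easy to find. The pull-back of a non-elementary foliation by a finite map $X\to\P^2$ is non-elementary, since directed closed currents can be pushed forward. Those of its singularities which lie above regular points have a holomorphic first integral, so they are not hyperbolic. We do not study the closed currents themselves. For hyperbolic singularities they are described in \cite{DNS22}.

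\medskip

Our other results are quantitative. Let $(Z_t)_{t\ge0}$ be the Brownian motion along the leaves for the metric induced by $\omega$. It never reaches $E$ (Lemma \ref{l:life}). The \textit{heat operators} are
\[
\oP_tf(x):=\E_x f(Z_t),\qquad x\in X^*.
\]
Let $W^{1,2}$ be the usual Sobolev space of the real four-dimensional manifold $X$. In the next three statements, $T$ is the current given by Theorem \ref{thm:A} and $m:=T\wedge\omega$.

\begin{mainthm}[Spectral gap]\label{thm:B}
Let $\F$ be a non-elementary holomorphic foliation, with arbitrary singularities, on a compact K\"ahler surface. Then the operators $\oP_t$ and the functional $\oN f:=\int f\,dm$, defined for smooth $f$, extend continuously to $W^{1,2}$. There are constants $C,c>0$ such that
\[
\|\oP_tf-\oN f\|_{W^{1,2}}\le Ce^{-ct}\|f\|_{W^{1,2}}
\quad\text{for all } f\in W^{1,2} \text{ and } t\ge0 .
\]
\end{mainthm}

This norm involves derivatives in all directions, although the diffusion only moves along the leaves. Since $m$ is continuous on $W^{1,2}$, the theorem gives information on $m$ even when this measure is singular.

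\begin{mainthm}[Exponential mixing and Central Limit Theorem]\label{thm:C}
Let $\F$ be as in Theorem \ref{thm:B}. There are constants $C,c>0$ such that, for $f\in\Cc^1(X)$, $g\in L^\infty(m)$ and $t\ge0$,
\[
\Big|\int g\,\oP_tf\,dm-\int g\,dm\int f\,dm\Big|\le Ce^{-ct}\|g\|_{L^\infty(m)}\|f\|_{W^{1,2}} .
\]
Moreover, if $Z_0$ has law $m$, then $t^{-1/2}\int_0^t(f(Z_s)-\oN f)\,ds$ converges in law, as $t\to\infty$, to a centered normal distribution, possibly of zero variance.
\end{mainthm}

Ergodic theorems without a rate were obtained in \cite{DNS12} for the diffusion associated with the Poincar\'e metric of the leaves, when the singularities are linearizable. We know of no earlier exponential rate for a singular non-elementary foliation, even a generic one on $\P^2$. For such generic foliations we obtain more.

\begin{mainthm}[Uniform exponential equidistribution]\label{thm:D}
Let $\F$ be a non-elementary holomorphic foliation with non-degenerate singularities on a compact K\"ahler surface. There are constants $C,c>0$ such that
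\[
\sup_{x\in X^*}\Big|\oP_tf(x)-\int f\,dm\Big|\le Ce^{-ct}\|f\|_{\Cc^1}
\quad\text{for all } f\in\Cc^1(X) \text{ and } t\ge0 .
\]
\end{mainthm}

These singularities need not be hyperbolic or linearizable. We do not know whether Theorem \ref{thm:D} holds for degenerate ones. Our rates refer to the metric $\omega$, and we claim none for the Poincar\'e metric.

\medskip

In \cite{DKW21,DKW23}, the control of the energy comes from conformal invariance in dimension one. Here we use instead a fact specific to dimension two: a real $(1,1)$-form $\theta$ with zero trace for some Hermitian metric satisfies $\theta\wedge\theta\le0$. We approximate the leafwise Laplacian by the Laplacians of Hermitian metrics on $X$ and integrate this inequality. No derivative of these metrics appears, so the singularities produce no error term.

The same pointwise inequality underlies the work of Buchdahl \cite{Buc} and Lamari \cite{Lam} on K\"ahler surfaces. Our use of it can be seen as dual to the Hodge--Riemann argument of \cite{FS05,DNS22}. From that theory we need the finiteness of the energy of harmonic currents, recalled in Theorem \ref{t:FS}.

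\medskip

\noindent\textbf{Organization.} Section \ref{s:prelim} collects facts on harmonic currents. Section \ref{s:heat} introduces the elliptic perturbations of $\oP_t$ and the basic energy identity. Theorem \ref{thm:A} is proved in Section \ref{s:unique}, Theorems \ref{thm:B} and \ref{thm:C} in Section \ref{s:gap}, and Theorem \ref{thm:D} in Section \ref{s:uniform}.

\medskip

\noindent\textbf{Notations.} We write $\lesssim$ for an inequality valid up to a constant factor. Functions are real unless stated otherwise. The space of bounded continuous functions on $X^*$ is $\Cc_b$. The norm $\|\cdot\|_2$ refers to the volume form $dV:=\omega^2/2$. We set
\[
\En(u,v):={\rm Re}\int_X i\partial u\wedge\dbar v\wedge\omega,\qquad \En(u):=\En(u,u),\qquad
\|u\|^2_{W^{1,2}}:=\|u\|_2^2+\En(u).
\]
The energy $\En$ is convex and lower semicontinuous on $L^2$. For smooth functions, $\En(u,v)=-\int v\,\ddb u\wedge\omega$.

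\section{Preliminary results}\label{s:prelim}

In Sections \ref{s:prelim} to \ref{s:unique}, the foliation is arbitrary unless stated otherwise.

\subsection{Directed currents}

A \textit{flow box} is a bidisc $U\simeq\D\times\D$, relatively compact in $X^*$, whose holomorphic coordinates $(z,w)$ extend to a neighborhood of $\overline U$ and in which $\F$ is given by $dw=0$. The discs $\D\times\{w\}$ are its \textit{plaques}. We write $u_z$ for $\partial u/\partial z$, and similarly for other derivatives.

For a real $(1,1)$-form $\phi$, define the function $\tr\phi$ on $X^*$ by $\phi|_L=(\tr\phi)\,\omega|_L$ for every leaf $L$. The operator $\Delta u:=\tr(\ddb u)$ is half the Laplace--Beltrami operator of the leaves. If $\nabla$ denotes the gradient along the leaves, then
\begin{equation}\label{e:leibniz}
\Delta(uv)=u\Delta v+v\Delta u+\nabla u\cdot\nabla v .
\end{equation}
Let $\Dc$ be the space of $u\in\Cc_b$ which are smooth along the leaves and satisfy $\Delta u\in\Cc_b$. For $u\in\Dc$, Green's representation formula on the plaques shows that $\nabla u$ is continuous on $X^*$. It also bounds $|\nabla u|$ on each compact set by a constant times $\|u\|_\infty+\|\Delta u\|_\infty$.

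Let $T$ be a directed positive current on $X^*$ and $m:=T\wedge\omega$. Then $\langle T,\phi\rangle=\int\tr\phi\,dm$. If $\partial\dbar T=0$ on $X^*$, then in each flow box
\begin{equation}\label{e:local}
T=\int_\D h_w\,[\D\times\{w\}]\,d\nu(w),
\end{equation}
where $\nu$ is a positive Radon measure and the $h_w$ are positive harmonic functions of $z$ with $h_w(0)=1$, depending measurably on $w$. See \cite{Gar,DNS12}.

\subsection{Integration by parts}

Fix a smooth function $\ell\le0$ on $X^*$ which equals $\log\|x\|^2$ near each point of $E$, in holomorphic coordinates centered there. Near $E$, the function $\ell$ is plurisubharmonic and $e^\ell$ is smooth and strictly plurisubharmonic. So there are constants $A,a_0>0$ such that, on $X^*$,
\begin{equation}\label{e:ell}
\Delta\ell\ge-A\qquad\text{and}\qquad
\Delta\ell+\tfrac12|\nabla\ell|^2=e^{-\ell}\Delta e^\ell\ge a_0e^{-\ell}-A .
\end{equation}
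The next two lemmas are of a standard type, compare \cite{Gar,BS,DNS12}. We prove them to make clear that the nature of the singularities plays no role.

\begin{lemma}\label{l:atom}
A positive $\partial\dbar$-closed $(1,1)$-current $S$ on $X$ has no mass on $E$.
\end{lemma}

\begin{proof}
In coordinates centered at a point of $E$, take a smooth function $\psi$ with compact support which equals $\|x\|^2$ near $0$. Set $\psi_\delta(x):=\delta^2\psi(x/\delta)$. The forms $\ddb\psi_\delta$ are uniformly bounded and equal $\ddb\|x\|^2$ at $0$. At every other point they tend to zero with $\delta$. It remains to let $\delta\to0$ in $\langle S,\ddb\psi_\delta\rangle=0$.
\end{proof}

\begin{lemma}\label{l:parts}
Let $T$ be a directed positive $\partial\dbar$-closed current of finite mass on $X^*$, and let $m:=T\wedge\omega$.
\begin{enumerate}
\item For $u\in\Dc$ we have $\int\Delta u\,dm=0$ and $\int|\nabla u|^2dm=-2\int u\Delta u\,dm$.
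\item The extension of $T$ by zero is a harmonic current. It is closed if $T$ is closed on $X^*$.
\item If $T'\le T$ is a harmonic current, then $T'=\rho T$, where $\rho$ is constant on $\nu$-almost every plaque of every flow box.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a smooth convex non-decreasing function $g$ with $g(s)=0$ for $s\le-2$ and $g(s)=1+s$ for $s\ge-1/2$. For $R\ge1$, set $\chi_R:=g(\ell/R)$. These functions have compact support in $X^*$, take values in $[0,1]$ and tend to $1$ on $X^*$. By \eqref{e:ell}, $\Delta\chi_R\ge-A/R$. As $\Delta\chi_R$ and $\Delta(\chi_R^2)$ have zero integral, we get
\begin{equation}\label{e:cutoff}
\int|\Delta\chi_R|\,dm+\int|\nabla\chi_R|^2dm\lesssim 1/R .
\end{equation}

(1) If $v\in\Dc$ has compact support in $X^*$, then $\int\Delta v\,dm=0$. This follows from a partition of unity, \eqref{e:local} and Green's formula. For $v=\chi_R^2u^2$ we obtain
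\[
0=\int\Big(\chi_R^2\big(2u\Delta u+|\nabla u|^2\big)+u^2\Delta(\chi_R^2)+4\chi_Ru\,\nabla\chi_R\cdot\nabla u\Big)dm .
\]
By \eqref{e:cutoff}, the number $N_R:=\|\chi_R\nabla u\|_{L^2(m)}$ satisfies $N_R^2\lesssim1+N_R$. Hence $|\nabla u|\in L^2(m)$. Now take $v=\chi_Ru$ and $v=\chi_Ru^2$, expand by \eqref{e:leibniz} and let $R\to\infty$.

(2) The first assertion is (1) for $u\in\Cc^\infty(X)$. If $T$ is closed on $X^*$ and $\gamma$ is a smooth $1$-form on $X$, then $\langle T,\chi_Rd\gamma\rangle=-\langle T,d\chi_R\wedge\gamma\rangle$. The last quantity tends to zero by \eqref{e:cutoff}.

(3) Let $\rho$ be the density of $T'$ with respect to $T$. By \eqref{e:local} for both currents, on almost every plaque $\rho h_w$ is a harmonic function between $0$ and $h_w$. Then \eqref{e:leibniz} gives $\Delta(\rho^2h_w)=|\nabla\rho|^2h_w$. Therefore
\[
\int\chi_R|\nabla\rho|^2dm=\int\rho^2\Delta\chi_R\,dm\longrightarrow0,
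\]
and $\nabla\rho=0$ almost everywhere for $m$.
\end{proof}

\subsection{Totally non-closed currents}

We say that a harmonic current is \textit{totally non-closed} if, in every flow box, $h_w$ is non-constant for $\nu$-almost every $w$.

\begin{lemma}\label{l:decomp}
Every harmonic current $T$ is the sum of a closed harmonic current and a totally non-closed one.
\end{lemma}

\begin{proof}
In a flow box we have $dT=\tau\wedge T$, where $\tau:=d\log h_w$ along the plaques. This identity shows that the leafwise form $\tau$ is defined $m$-almost everywhere, independently of the flow box. On a plaque, $\tau$ either vanishes identically or has isolated zeros. So $\mathbf 1_{\{\tau=0\}}T$ is obtained by keeping in \eqref{e:local} the plaques where $h_w$ is constant, and $\mathbf 1_{\{\tau\ne0\}}T$ by keeping the others. We conclude with Lemmas \ref{l:atom} and \ref{l:parts}-(2).
\end{proof}

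We will use the following finite energy theorem. See also \cite[Section 2]{DNS22}.

\begin{theorem}[Forn\ae ss--Sibony {\cite[Section 2]{FS05}}]\label{t:FS}
Let $T$ be a positive $\partial\dbar$-closed $(1,1)$-current on a compact K\"ahler surface. Then $T=\Omega+\partial\beta+\overline{\partial\beta}$, where $\Omega$ is a smooth closed form and $\beta$ is a $(0,1)$-current such that $\dbar\beta$ is of class $L^2$.
\end{theorem}

In particular, $T+\dbar\beta+\partial\overline\beta$ is closed. Hence there is a constant $C_T$ such that
\begin{equation}\label{e:FS}
|\langle T,d\gamma\rangle|\le C_T\|d\gamma\|_2\qquad\text{for every smooth $1$-form }\gamma .
\end{equation}
The next lemma is a version of the classical fact that a measure in the dual of $W^{1,2}$ does not charge sets of zero capacity, see \cite{BB}.

\begin{lemma}\label{l:diffuse}
Let $T$ be a totally non-closed harmonic current and $m:=T\wedge\omega$. Let $g_k$ be uniformly bounded, continuous, complex-valued functions on an open set $O\subset X^*$. If $g_k\to0$ in $W^{1,2}(O)$, then $\int_O|g_k|\,dm\to0$. In particular, the measures $\nu$ in \eqref{e:local} have no atoms.
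\end{lemma}

\begin{proof}
In a flow box $U\subset O$, consider the complex measure
\[
\lambda:=\frac{\partial h_w}{\partial\overline z}\,dz\wedge d\overline z\,d\nu(w).
\]
It is locally finite by Harnack's inequality. By hypothesis, $m$ is absolutely continuous with respect to $|\lambda|$ on $U$. Applying \eqref{e:FS} to $\gamma=\psi\,dz$ gives $|\int\psi\,d\lambda|\lesssim\|\psi\|_{W^{1,2}}$ for complex-valued $\psi\in\Cc_c^\infty(U)$. By convolution, this also holds for continuous $\psi\in W^{1,2}$ with compact support in $U$.

It follows that $\int\psi|g_k|\,d\lambda\to0$ for every $\psi\in\Cc^\infty_c(U)$. Since the $g_k$ are uniformly bounded, the same is true for every $\psi\in L^1(|\lambda|)$, by density. Thus $\int_K|g_k|\,d|\lambda|\to0$ for every compact set $K\subset U$, and $g_k\to0$ in $m$-measure on $K$. As $m$ is finite, the first assertion follows.

Given $w_0\in\D$, there are continuous functions $0\le g_k\le1$ of $w$ with $g_k(w_0)=1$ which tend to zero in $W^{1,2}(\D)$. So $\nu(\{w_0\})=0$.
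\end{proof}

\section{The heat operators $\oP_t$ and their perturbations}\label{s:heat}

In this section we approximate $\Delta$ by elliptic operators defined on the whole of $X$. All our energy computations will be made for these operators, with smooth functions on a compact manifold.

\subsection{Elliptic approximation}

The leafwise Brownian motion is the diffusion on $X^*$ generated by $\Delta$. In a flow box, $\Delta$ is a positive smooth multiple of $\partial^2/\partial z\partial\overline z$. So this diffusion locally solves a stochastic differential equation with smooth coefficients. It is determined by its martingale problem until it leaves all the compact subsets of $X^*$, see \cite{SV}. Let $\tau_R$ be the first time when $\ell(Z_t)\le-R$.

\begin{lemma}\label{l:life}
For $x\in X^*$ and $R>0$, we have $\Prob_x(\tau_R\le t)\le(|\ell(x)|+At)/R$. In particular, $Z_t$ is almost surely defined and in $X^*$ for all $t\ge0$.
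\end{lemma}

\begin{proof}
The set $\{\ell\ge-R\}$ is compact in $X^*$. Dynkin's formula and \eqref{e:ell} give $\E_x|\ell(Z_{t\wedge\tau_R})|\le|\ell(x)|+At$. We conclude by Markov's inequality.
\end{proof}

Gluing the forms $i\alpha_j\wedge\overline{\alpha_j}$ with a partition of unity, we get a smooth semi-positive $(1,1)$-form $\eta$ on $X$. For $\ep>0$, set
\[
\tr_\ep\phi:=\frac{\phi\wedge(\eta+\ep\omega)}{\omega\wedge(\eta+\ep\omega)}
\qquad\text{and}\qquad \Delta_\ep u:=\tr_\ep(\ddb u).
\]
At a given point, choose $(1,0)$-forms $e_1,e_2$ such that $\omega=ie_1\wedge\overline e_1+ie_2\wedge\overline e_2$ and $\eta=a\,ie_2\wedge\overline e_2$. On $X^*$ we have $a>0$, and $\ker e_2$ is tangent to the leaf. For a real form $\phi=\sum\phi_{jk}\,ie_j\wedge\overline e_k$, we find
\begin{equation}\label{e:frame}
\begin{gathered}
\tr_\ep\phi=(1-q)\phi_{11}+q\phi_{22},\quad\text{where}\quad q:=\frac{\ep}{a+2\ep}\in(0,1/2],\\
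\phi\wedge\omega=(\phi_{11}+\phi_{22})\,dV,\qquad \phi\wedge\phi=2\big(\phi_{11}\phi_{22}-|\phi_{12}|^2\big)\,dV .
\end{gathered}
\end{equation}
Thus, for $\phi$ smooth on $X$, the functions $\tr_\ep\phi$ are smooth and uniformly bounded. They tend to $\tr\phi=\phi_{11}$ locally uniformly on $X^*$ as $\ep\to0$. Moreover,
\begin{equation}\label{e:negative}
\tr_\ep\phi=0\quad\Longrightarrow\quad\phi\wedge\phi\le0 .
\end{equation}

The operator $\Delta_\ep$ is elliptic on $X$. Let $\oP^\ep_t$ be its Markov semigroup. For $\kappa>0$, define the normalized resolvents
\[
\oR_\kappa f:=\kappa\int_0^\infty e^{-\kappa t}\oP_tf\,dt
\qquad\text{and}\qquad
\oR^\ep_\kappa f:=\kappa\int_0^\infty e^{-\kappa t}\oP^\ep_tf\,dt .
\]
None of these operators increases the sup norm. For $f\in\Cc^\infty(X)$, the function $\oP^\ep_tf$ is smooth on $[0,\infty)\times X$, and $\oR^\ep_\kappa f$ is the smooth solution of $\Delta_\ep u=\kappa(u-f)$.

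\begin{proposition}\label{p:limit}
Let $f_\ep\in\Cc^0(X)$ be uniformly bounded and converge to $f$ locally uniformly on $X^*$ as $\ep\to0$. Then $\oP_t^\ep f_\ep\to\oP_tf$ and $\oR_\kappa^\ep f_\ep\to\oR_\kappa f$, locally uniformly on $X^*$ and in $L^2$. The operators $\oP_t$ and $\oR_\kappa$ preserve $\Cc_b$.
\end{proposition}

\begin{proof}
Let $\ep_k\to0$ and $x_k\to x\in X^*$. Consider the diffusions generated by $\Delta_{\ep_k}$ and started at $x_k$. For each $\psi\in\Cc^\infty(X)$, the functions $\Delta_{\ep_k}\psi$ are uniformly bounded. So, after embedding $X$ in a Euclidean space, these processes have uniformly bounded drift and diffusion coefficients. Their laws on $\Cc^0([0,\infty),X)$ are therefore tight.

If $\psi$ has compact support in $X^*$, then $\Delta_{\ep_k}\psi\to\Delta\psi$ uniformly. Hence any limit law solves the martingale problem of $\Delta$ for such $\psi$. It thus agrees with the law of the leafwise Brownian motion up to each time $\tau_R$. By Lemma \ref{l:life}, the two laws are equal.

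Since $Z_t\in X^*$ almost surely, we obtain $\oP_t^{\ep_k}f_{\ep_k}(x_k)\to\oP_tf(x)$. The sequences being arbitrary, $\oP_tf$ is continuous and the convergence is locally uniform. The other convergences follow by dominated convergence. Finally, every $f\in\Cc_b$ is the limit of the admissible family $f_\ep:=\chi_{1/\ep}f$.
\end{proof}

\begin{corollary}\label{c:stationary}
Let $f$ be bounded and smooth on $X^*$. Then $u:=\oR_\kappa f$ belongs to $\Dc$ and $\Delta u=\kappa(u-f)$. For every harmonic current $T$, the measure $m=T\wedge\omega$ is invariant under $\oR_\kappa$ and $\oP_t$.
\end{corollary}

\begin{proof}
The equation is the resolvent equation on each leaf, and $u$ is smooth along the leaves by elliptic regularity. So $u\in\Dc$ by Proposition \ref{p:limit}. Lemma \ref{l:parts}-(1) gives $\int\oR_\kappa f\,dm=\int f\,dm$ for all $\kappa>0$. By uniqueness of the Laplace transform, the continuous function $t\mapsto\int\oP_tf\,dm$ is constant. These functions $f$ determine finite measures on $X^*$, so $m$ is invariant.
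\end{proof}

\subsection{Dissipation of energy}

For $u\in\Cc^\infty(X)$, define the $4$-form
\begin{equation}\label{e:D}
D_\ep(u):=2\,(\Delta_\ep u)\,\ddb u\wedge\omega-(\ddb u)^2 .
\end{equation}
The following result is our substitute for conformal invariance.

\begin{proposition}\label{p:dissipation}
For $u\in\Cc^\infty(X)$ and $\ep>0$, we have
\[
\int_XD_\ep(u)=-2\,\En(u,\Delta_\ep u)\qquad\text{and}\qquad D_\ep(u)\ge2(\Delta_\ep u)^2\,dV .
\]
On each flow box, $|\dbar(u_z)|^2\,dV\lesssim D_\ep(u)$, with a constant independent of $u$ and $\ep$.
\end{proposition}

\begin{proof}
The identity holds because $\int(\ddb u)^2=0$ by Stokes' formula. Let $u_{jk}$ be the coefficients of $\ddb u$ in the above frame. By \eqref{e:frame}, the products $u_{11}u_{22}$ cancel in \eqref{e:D}, and
\[
D_\ep(u)=2\big((1-q)u_{11}^2+q\,u_{22}^2+|u_{12}|^2\big)\,dV .
\]
The first inequality follows by convexity of the square. The form $\dbar(u_z)$ is the contraction of $\partial\dbar u$ with $\partial/\partial z$, which lies in $\ker e_2$. So it is a bounded multiple of $u_{11}\overline e_1+u_{12}\overline e_2$. As $q\le1/2$, the second inequality follows.
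\end{proof}

In particular, for $f\in\Cc^\infty(X)$ and $u(t):=\oP^\ep_tf$,
\begin{equation}\label{e:energy}
\En(u(t))+\int_0^t\!\!\int_XD_\ep(u(s))\,ds=\En(f).
\end{equation}

\section{Unique ergodicity}\label{s:unique}

We now prove Theorem \ref{thm:A}. The main point is that the leafwise averages of a $\partial\dbar$-closed form become constant in the Sobolev norm.

\begin{proposition}\label{p:key}
Let $\phi$ be a smooth real $(1,1)$-form on $X$ with $\partial\dbar\phi=0$. There is a constant $C_\phi$ such that $\En(\oR_\kappa\tr\phi)\le C_\phi\,\kappa$ for every $\kappa>0$.
\end{proposition}

\begin{proof}
Let $u:=\oR^\ep_\kappa\tr_\ep\phi$. This function is smooth on $X$ and bounded independently of $\ep$ and $\kappa$. The resolvent equation says that the form
\[
\theta:=\kappa^{-1}\ddb u+\phi-u\,\omega
\]
satisfies $\tr_\ep\theta=0$. By Stokes' formula, $\int(\ddb u)^2=\int\ddb u\wedge\phi=0$. So \eqref{e:negative} gives
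\[
0\ge\int_X\theta\wedge\theta=\frac2\kappa\,\En(u)+\int_X(\phi-u\,\omega)^2 .
\]
The last integral is bounded independently of $\ep$ and $\kappa$. Hence $\En(u)\le C_\phi\kappa$. We let $\ep\to0$, using Proposition \ref{p:limit} and the lower semicontinuity of $\En$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Harmonic currents of mass one exist by \cite{BS}. In view of Lemma \ref{l:decomp}, both assertions follow if any two totally non-closed harmonic currents $T_1,T_2$ of mass one are equal. Set $m_j:=T_j\wedge\omega$.

Let $\gamma$ be a smooth real $1$-form and let $\phi$ be the $(1,1)$-part of $d\gamma$. Then $\partial\dbar\phi=0$. The functions $u_\kappa:=\oR_\kappa\tr\phi$ are continuous on $X^*$ and uniformly bounded. By Proposition \ref{p:key} and the Poincar\'e inequality on $X$, they converge in $W^{1,2}$ to a constant $b$ along a sequence $\kappa\to0$. Corollary \ref{c:stationary} and Lemma \ref{l:diffuse} give
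\[
\langle T_j,d\gamma\rangle=\int\tr\phi\,dm_j=\int u_\kappa\,dm_j\longrightarrow b\qquad\text{for } j=1,2 .
\]
The number $b$ does not depend on $j$. Since $\gamma$ is arbitrary, $T_1-T_2$ is closed.

Write $T:=T_1+T_2$ in a flow box as in \eqref{e:local}. By Lemma \ref{l:parts}-(3), $T_j=\rho_j(w)T$ with $\rho_1+\rho_2=1$. The currents $T_j$ being totally non-closed, $h_w$ is non-constant for $\nu$-almost every $w$. On the other hand, $T_1-T_2$ is closed, so $(\rho_1(w)-\rho_2(w))\,h_w$ is constant for $\nu$-almost every $w$. Hence $\rho_1=\rho_2$ and $T_1=T_2$ on $X^*$. Lemma \ref{l:atom} ends the proof.
\end{proof}

As in \cite{FS05,FS10,DNS22}, uniqueness implies that every leaf is equidistributed.

\begin{corollary}\label{cor:leaves}
Let $\F$ be non-elementary and let $T$ and $m$ be as in the introduction.
\begin{enumerate}
\item For every $x\in X^*$, the measures $t^{-1}\int_0^t\delta_{Z_s}ds$ converge to $m$, $\Prob_x$-almost surely.
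\item Every leaf $L$ has a universal covering $\varphi:\D\to L$. The currents $N_r:=\varphi_*\big(\log^+(r/|\zeta|)\,[\D]\big)$, divided by their masses, converge to $T$ as $r\to1$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The currents $T_t:\phi\mapsto t^{-1}\int_0^t\tr\phi(Z_s)\,ds$ are positive, directed and of mass one. For smooth $\psi$, It\^o's formula gives $t\langle T_t,\ddb\psi\rangle=\psi(Z_t)-\psi(x)-M_t$, where $M_t$ is a martingale with quadratic variation $O(t)$. So $\langle T_t,\ddb\psi\rangle\to0$ almost surely. Using a countable dense set of $\psi$, we see that almost surely all the limit values of $T_t$ are harmonic. They equal $T$ by Theorem \ref{thm:A}.

(2) A leaf covered by $\C$ or $\P^1$ would produce a non-zero directed positive closed current, by Ahlfors' lemma. So $L$ is covered by $\D$. The mass of $N_r$ is a constant multiple of the expected time at which the Brownian motion, lifted from $0$, leaves $\{|\zeta|<r\}$. It tends to infinity by Lemma \ref{l:life}. The mass of $\ddb N_r$ is bounded by Jensen's formula. Hence all the limit values of the normalized currents are harmonic, and they equal $T$.
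\end{proof}

\section{Spectrum of $\oP_t$ on the Sobolev space $W^{1,2}$}\label{s:gap}

In this section $\F$ is non-elementary, so $T$ is totally non-closed by Lemma \ref{l:decomp}. We prove Theorem \ref{thm:B} in three steps. The operators $\oP_t$ do not increase the energy. Their common fixed points are constant. Finally, the absence of a gap would produce a directed closed current.

\subsection{Action on the Sobolev space}

Set $\Bc:=W^{1,2}\cap\Cc_b$.

\begin{lemma}\label{l:bounded}
The operators $\oP_t$ preserve $\Bc$ and extend to a semigroup of bounded operators on $W^{1,2}$. For $f\in W^{1,2}$ and $s\ge0$,
\[
\En(\oP_sf)\le\En(f),\qquad\|\oP_sf-f\|_2^2\le s\,\En(f),\qquad
\int_0^\infty\|\oP_{t+s}f-\oP_tf\|_2^2\,dt\le s^2\En(f).
\]
\end{lemma}

\begin{proof}
Let $f$ be smooth and $u(t):=\oP_t^\ep f$. By \eqref{e:energy} and Proposition \ref{p:dissipation}, $\int_0^\infty\|\partial_tu\|_2^2\,dt\le\En(f)$. With \eqref{e:energy} and the Cauchy--Schwarz inequality, this gives the three estimates for $\oP^\ep_t$. They pass to the limit $\ep\to0$ by Proposition \ref{p:limit}, lower semicontinuity and Fatou's lemma. So $\oP_t$ extends to $W^{1,2}$ with the same estimates.

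If $f\in\Bc$, convolution in charts gives uniformly bounded smooth functions $f_j$ which tend to $f$ in $W^{1,2}$ and pointwise on $X^*$. Then $\oP_tf_j(x)\to\E_xf(Z_t)$ for all $x\in X^*$. So the extension agrees with the original operator on $\Bc$. In particular, it preserves $\Bc$. The semigroup law holds on $\Bc$, hence on $W^{1,2}$ by density.
\end{proof}

We will use twice the following interior estimate. Let $U$ be a flow box and $U'\Subset U$. If $u$ and $\dbar(u_z)$ are in $L^2(U)$, then
\begin{equation}\label{e:elliptic}
\|u_z\|_{W^{1,2}(U')}\lesssim\|\dbar(u_z)\|_{L^2(U)}+\|u\|_{L^2(U)} .
\end{equation}
Indeed, the right hand side bounds the $W^{-1,2}$-norms of $u_z$ and of its Euclidean Laplacian in the four real variables.

\subsection{Fixed points}

\begin{lemma}\label{l:abel}
For $f\in\Cc^\infty(X)$, the functions $u_\kappa:=\oR_\kappa f$ converge in $L^2$ to a constant along a sequence $\kappa\to0$.
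\end{lemma}

\begin{proof}
The function $v:=\oR_\kappa^\ep f$ satisfies $\En(v)\le\En(f)$, by \eqref{e:energy} and convexity. Proposition \ref{p:dissipation} gives
\[
\int_XD_\ep(v)=-2\kappa\,\En(v,v-f)\le2\kappa\,\En(f).
\]
Letting $\ep\to0$, we obtain $\En(u_\kappa)\le\En(f)$ and $\|\dbar((u_\kappa)_z)\|^2_{L^2(U)}\lesssim\kappa$ in each flow box $U$. By Rellich's theorem, $u_\kappa$ converges in $L^2$ to some $u\in W^{1,2}$ along a sequence $\kappa\to0$. In each flow box, $u_z$ is then a holomorphic function of $(z,w)$. We show that it vanishes.

Let $U'\Subset U$. By \eqref{e:elliptic} applied to $u_\kappa-u$, we have $(u_\kappa)_z\to u_z$ in $W^{1,2}(U')$. These functions are continuous and uniformly bounded on $U'$, because $u_\kappa\in\Dc$ and $u_\kappa,\Delta u_\kappa$ are uniformly bounded. By Lemma \ref{l:diffuse}, the convergence also holds in $L^1(U',m)$. But Lemma \ref{l:parts}-(1) gives
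\[
\int|\nabla u_\kappa|^2dm=-2\kappa\int u_\kappa(u_\kappa-f)\,dm\longrightarrow0 .
\]
So $u_z$ vanishes on $\nu$-almost every plaque. Choose $U$ with $m(U)>0$. Since $\nu$ has no atoms, $u_z$ vanishes on uncountably many plaques, hence on $U$. A change of flow box multiplies $u_z$ by a non-vanishing holomorphic function, and $X^*$ is connected. Therefore $u_z=0$ in all flow boxes.

The real function $u$ thus depends locally only on $w$. The current $i\partial u\wedge\dbar u=|u_w|^2\,i\,dw\wedge d\overline w$ is positive, directed, closed and of finite mass on $X^*$. It is zero by Lemma \ref{l:parts}-(2), since $\F$ is non-elementary. So $u$ is constant.
\end{proof}

Write $|f|_0:=\inf_{b\in\R}\|f-b\|_2$.

\begin{lemma}\label{l:weak}
If $u\in W^{1,2}$ and $\oP_tu=u$ for all $t$, then $u$ is constant. Moreover,
\[
\lim_{k\to\infty}\ \sup_{\En(f)\le1}\ \frac1k\int_0^k|\oP_tf|_0^2\,dt=0 .
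\]
\end{lemma}

\begin{proof}
For smooth $f$, we have $\En(\oP_tf-u)\le\En(f-u)$. By convexity, $\En(\oR_\kappa f-u)\le\En(f-u)$. Lemma \ref{l:abel} and lower semicontinuity give $\En(u)\le\En(f-u)$. Letting $f$ tend to $u$, we get $\En(u)=0$.

Fix $\delta>0$. We claim that there is a constant $C_\delta$ such that
\begin{equation}\label{e:compact}
|g|_0^2\le\delta+C_\delta\int_0^1\|\oP_sg-g\|_2^2\,ds\qquad\text{whenever }\En(g)\le1 .
\end{equation}
Otherwise, there are functions $g_j$ of zero mean, with $\En(g_j)\le1$ and $|g_j|_0^2\ge\delta$, for which the integral tends to zero. We may assume that $g_j\to u$ weakly in $W^{1,2}$. By Rellich's theorem, $\oP_sg_j\to\oP_su$ in $L^2$ for each $s\ge0$. So $|u|^2_0\ge\delta$, and $\oP_su=u$ for almost every $s\in[0,1]$ by Fatou's lemma. The set of $s$ with $\oP_su=u$ is stable under addition, so it contains all $s>0$. This contradicts the first assertion.

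We apply \eqref{e:compact} to $g=\oP_tf$ and integrate in $t$. By Lemma \ref{l:bounded}, the supremum in the statement is at most $\delta+C_\delta/k$.
\end{proof}

\subsection{Strict contraction}

The next proposition follows the scheme of \cite{DKW21,DKW23}. There is an additional difficulty here, since the energy could concentrate at the singular points.

\begin{proposition}\label{p:contraction}
There is an integer $k\ge1$ such that $\En(\oP_kf)\le\frac12\En(f)$ for all $f\in W^{1,2}$.
\end{proposition}

\begin{proof}
Suppose not. For each $k$, there is a smooth function $f_k$ with $\En(f_k)=1$ and $\En(\oP_kf_k)>1/2$. Denote by $\langle\cdot\rangle_k$ the average over $t\in[0,k]$. By Proposition \ref{p:limit}, lower semicontinuity, \eqref{e:energy} and Lemma \ref{l:weak}, we can choose $\ep_k>0$ so that $u_k(t):=\oP_t^{\ep_k}f_k$ satisfies
\begin{equation}\label{e:almost}
\frac12\le\En(u_k(t))\le1\ \text{ for } t\le k,\qquad
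\Big\langle\int_XD_{\ep_k}(u_k)\Big\rangle_k\le\frac1k,\qquad
\big\langle|u_k|_0^2\big\rangle_k\to0 .
\end{equation}
The positive currents $S_k:=\langle i\partial u_k\wedge\dbar u_k\rangle_k$ have mass between $1/2$ and $1$. After extracting a subsequence, they converge to a non-zero positive current $S$.

\smallskip
\noindent\textbf{Claim 1.} $S$ has no mass on $E$.
\smallskip

Write $u:=u_k(t)$ and $v:=\Delta_{\ep_k}u=\partial_tu$. A direct computation and \eqref{e:D} give
\[
\ddb\big(i\partial u\wedge\dbar u\big)=-(\ddb u)^2=D_{\ep_k}(u)-2v\,\ddb u\wedge\omega .
\]
Hence, for $\psi\in\Cc^\infty(X)$,
\begin{align*}
\int i\partial u\wedge\dbar u\wedge\ddb\psi
&=\int\psi\,D_{\ep_k}(u)+2\,\En(u,\psi v)\\
&=\int\psi\,D_{\ep_k}(u)+\frac{d}{dt}\int\psi\,i\partial u\wedge\dbar u\wedge\omega
+2\,{\rm Re}\int v\,i\partial u\wedge\dbar\psi\wedge\omega .
\end{align*}
We average over $t\in[0,k]$. By \eqref{e:almost}, the first two terms contribute $O(1/k)$. The third one contributes $O(\langle\|v\|_2\rangle_k)$, which is $O(1/\sqrt k)$ by Proposition \ref{p:dissipation} and \eqref{e:almost}. So $\partial\dbar S=0$ on $X$. The claim follows from Lemma \ref{l:atom}.

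\smallskip
\noindent\textbf{Claim 2.} $S$ is directed and closed on $X^*$.
\smallskip

Let $U$ be a flow box and $U'\Subset U$. Apply \eqref{e:elliptic} to $u_k(t)$ minus its mean. With Proposition \ref{p:dissipation} and \eqref{e:almost}, this yields
\begin{equation}\label{e:uz}
\big\langle\|(u_k)_z\|^2_{W^{1,2}(U')}\big\rangle_k\longrightarrow0 .
\end{equation}
The functions $(u_k)_w$ are bounded in $L^2(U')$. So the coefficients of $S_k$ involving $dz$ or $d\overline z$ tend to zero in $L^1(U')$. Thus $S=\sigma\,i\,dw\wedge d\overline w$ on $U'$, where $\sigma$ is the limit of $\langle|(u_k)_w|^2\rangle_k$. For a real function $u$ we have
\[
\frac{\partial}{\partial z}|u_w|^2=(u_z)_w\,u_{\overline w}+u_w\,(u_z)_{\overline w}.
\]
By \eqref{e:uz}, it follows that $\partial\sigma/\partial z=0$. As $\sigma$ is real, we also have $\partial\sigma/\partial\overline z=0$. This proves the claim.

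\smallskip
By the two claims and Lemma \ref{l:parts}-(2), $S$ is a non-zero directed positive closed current on $X$. This is impossible since $\F$ is non-elementary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Lemma \ref{l:bounded} and Proposition \ref{p:contraction}, there is $c>0$ such that $\En(\oP_tf)\lesssim e^{-2ct}\En(f)$. Lemma \ref{l:bounded} applied to $\oP_tf$ then gives
\[
\|\oP_{t+s}f-\oP_tf\|_2\lesssim e^{-ct}\En(f)^{1/2}\qquad\text{for }0\le s\le1 .
\]
So $\oP_tf$ converges in $W^{1,2}$ to a constant $b(f)$, and $\|\oP_tf-b(f)\|_{W^{1,2}}\lesssim e^{-ct}\En(f)^{1/2}$. The case $t=0$ shows that the functional $b$ is continuous. For $f\in\Bc$, Corollary \ref{c:stationary} and Lemma \ref{l:diffuse} give
\[
\int f\,dm=\int\oP_tf\,dm\longrightarrow b(f).
\]
Hence $b$ is the required extension of $\oN$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We may assume that $\oN f=0$. We have just seen that $\oN$ is given by integration against $m$ on all of $\Bc$. This space contains $|\oP_tf|$, so
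\[
\|\oP_tf\|_{L^1(m)}=\oN|\oP_tf|\lesssim\big\||\oP_tf|\big\|_{W^{1,2}}\le\|\oP_tf\|_{W^{1,2}}\lesssim e^{-ct}\|f\|_{W^{1,2}} .
\]
The first assertion follows.

Since $|\oP_tf|\le\|f\|_\infty$, the norms $\|\oP_tf\|_{L^2(m)}$ also decay exponentially. By density of $\Cc^1(X)$ in $L^2(m)$, the stationary process $(Z_t)$ is ergodic. Moreover, $-\int_0^\infty\oP_tf\,dt$ lies in the domain of the generator of $\oP_t$ on $L^2(m)$, and its image is $f$. For a stationary ergodic Markov process with continuous paths, the Central Limit Theorem holds for every function in the range of the $L^2$ generator \cite[Theorem 2.1]{Bha}. This gives the second assertion.
\end{proof}

\section{Uniform equidistribution}\label{s:uniform}

In this section $\F$ is non-elementary and its singularities are non-degenerate. Following \cite{DKW23}, we show that $\oP_tf$ has a logarithmic modulus of continuity which grows slowly with $t$. We then combine this with the spectral gap.

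\begin{proposition}\label{p:log}
Let $f\in\Cc^1(X)$ and $t\ge0$. For distinct points $x,y\in X^*$, we have
\[
|\oP_tf(x)-\oP_tf(y)|\le C\,\frac{1+t+|\ell(x)|}{\big(1+|\log{\rm dist}(x,y)|\big)^{1/3}}\,\|f\|_{\Cc^1},
\]
where $C$ is independent of $f,t,x$ and $y$.
\end{proposition}

\begin{proof}
Fix an isometric embedding $\iota$ of $X$ in some $\R^N$. The Riemannian and Euclidean distances are comparable. We may assume that $\|f\|_{\Cc^1}\le1$ and $\delta:=|x-y|\le1/e$. Set $R:=|\log\delta|^{1/3}\ge1$. We may also assume that $|\ell(x)|<R$, since otherwise the estimate is trivial.

For $p\in X^*$, let $\Pi(p)$ be the orthogonal projection of $\R^N$ onto the tangent plane of the leaf through $p$. Let $H:=\Delta\iota$. The leafwise Brownian motion solves the It\^o equation
\[
dZ_t=\Pi(Z_t)\,dB_t+H(Z_t)\,dt,
\]
where $B_t$ is a standard Brownian motion in $\R^N$. Both $\Pi(p)$ and $H(p)$ are smooth functions of the tangent line to the leaf, seen as a point of the compact manifold $\P(TX)$. Near a non-degenerate singularity, this line is spanned by a holomorphic vector field whose norm is comparable to $e^{\ell/2}$. Therefore
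\begin{equation}\label{e:lip}
|\Pi(p)-\Pi(p')|+|H(p)-H(p')|\lesssim e^{-\ell(p)/2}|p-p'|\qquad\text{for } p,p'\in X^* .
\end{equation}
This is the only place where non-degeneracy is used.

Let $Z_t$ and $Z'_t$ be the solutions started at $x$ and $y$ and driven by the same $B_t$. Let $\tau_R$ be the stopping time of Lemma \ref{l:life} for $Z_t$. On $\{\ell\ge-R\}$, the estimates \eqref{e:ell} give
\[
\Delta\big((\ell+R+1)^2\big)=2\Delta\ell+|\nabla\ell|^2+2(\ell+R)\Delta\ell\ge2a_0e^{-\ell}-2A(1+R).
\]
By Dynkin's formula,
\begin{equation}\label{e:clock}
\E\int_0^{t\wedge\tau_R}e^{-\ell(Z_s)}ds\lesssim R^2(1+t).
\end{equation}

Consider the non-negative function $G(\xi):=\log(1+|\xi|^2/\delta^2)$ on $\R^N$. The quantities $|\xi|\,|DG(\xi)|$ and $|\xi|^2|D^2G(\xi)|$ are bounded independently of $\delta$. By It\^o's formula and \eqref{e:lip}, the drift of $G(Z_s-Z'_s)$ is $O(e^{-\ell(Z_s)})$. Since $G(x-y)=\log2$, we deduce from \eqref{e:clock} that
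\[
\E\,G\big(Z_{t\wedge\tau_R}-Z'_{t\wedge\tau_R}\big)\lesssim R^2(1+t).
\]
If $|\xi|\ge\sqrt\delta$, then $G(\xi)\ge|\log\delta|=R^3$. So Markov's inequality and Lemma \ref{l:life} give
\[
\Prob\big(|Z_t-Z'_t|\ge\sqrt\delta\big)\lesssim\frac{1+t+|\ell(x)|}{R}.
\]
Outside this event, $|f(Z_t)-f(Z'_t)|\lesssim\sqrt\delta\lesssim1/R$. The proposition follows.
\end{proof}

The Moser--Trudinger inequality does not hold for $W^{1,2}$ in four real dimensions. We apply it on a transversal, after integrating along the plaques.

\begin{proof}[Proof of Theorem \ref{thm:D}]
Assume that $\oN f=0$, $\|f\|_{\Cc^1}\le1$ and $t\ge1$. Let $c$ be as in Theorem \ref{thm:B}. In a flow box, set
\[
g_t(w):=\int_\D|\oP_tf(z,w)|\,i\,dz\wedge d\overline z .
\]
Theorem \ref{thm:B} and the Cauchy--Schwarz inequality give $\|g_t\|_{W^{1,2}(\D)}\lesssim e^{-ct}$.

By the Moser--Trudinger inequality \cite{Mos}, there is $\alpha>0$ such that the integral of $e^{\alpha g^2}$ over $\D$ is bounded on the unit ball of $W^{1,2}(\D)$. By Jensen's inequality, the mean of $g_t$ on a disc of radius $\delta\le1/e$ in $\D$ is thus $O(e^{-ct}|\log\delta|^{1/2})$. Proposition \ref{p:log} compares this mean with the value at the center. For $|w|\le1/2$ we obtain
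\[
g_t(w)\lesssim e^{-ct}|\log\delta|^{1/2}+(1+t)|\log\delta|^{-1/3}.
\]
The choice $|\log\delta|=e^{ct}$ yields $g_t(w)\lesssim e^{-ct/4}$.

The function $\oP_tf$ is bounded by $1$ and solves the heat equation on the plaques. By interior parabolic estimates, it is Lipschitz in $z$ for $|z|\le3/4$, uniformly in $w$ and $t\ge1$. Hence $|\oP_tf(z,w)|^3\lesssim g_t(w)$ for $|z|\le1/2$. So, for every compact set $K\subset X^*$, there is a constant $C_K$ such that
\begin{equation}\label{e:oncompact}
\sup_K|\oP_tf|\le C_K\,e^{-ct/12}\qquad\text{for all } t\ge0 .
\end{equation}

It remains to consider points near $E$. Let $O$ be a small open neighborhood of $E$ such that $\Delta e^\ell\ge a_0/2$ on $O\setminus E$. Let $\tau$ be the exit time from $O$. As $0<e^\ell\le1$, Dynkin's formula gives $\E_x\tau\le2/a_0$ for all $x\in O\setminus E$. By the Markov property, $\Prob_x(\tau>4j/a_0)\le2^{-j}$ for every integer $j\ge0$. The strong Markov property and \eqref{e:oncompact} for $K=X\setminus O$ now give
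\[
|\oP_tf(x)|\le\Prob_x(\tau>t/2)+C_K\,e^{-ct/24}.
\]
Both terms decay exponentially, uniformly in $x$. The theorem follows.
\end{proof}

\end{document}
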